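\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\1}{\mathbf 1}
\newcommand{\sig}{\overline\sigma}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Failure of Mott's law in one dimension]
{Low-frequency conductivity and the failure of Mott's law for
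one-dimensional Anderson--Bernoulli operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the order of the low-frequency ac conductivity of the
one-dimensional Anderson model for every bounded nondegenerate
single-site law. At positive temperature, the conductivity averaged
over frequencies up to $\omega$ is comparable to
$\omega\,\CC(\omega)\log^2\omega$. Here $\CC(\omega)$ is the
probability that two independent samples from the density of states
lie within $\omega$ of each other. Hence Mott's law
$\omega^2\log^2\omega$ holds if and only if the density of states is
square integrable. It fails by a power of $\omega$ for symmetric
Bernoulli potentials whose two values differ by more than $3$,
although all states are exponentially localized. We also prove
zero-temperature versions. In place of spectral averaging, we use
Han's exact drift identity for phase functions of inverse stationary
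measures.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the absorption of low-frequency radiation by an
Anderson--Bernoulli chain. Mott \cite{Mott} argued that a localized
system absorbs at frequency $\omega$ through pairs of wells with
nearly equal energies, at the distance of order $|\log\omega|$ where
their tunnelling amplitude is about $\omega$. Counting these pairs in
one dimension predicts a conductivity of order $\omega^2\log^2\omega$.

The argument is so general that its conclusion has been expected to
hold in the localized regime whatever the details of the model; see
\cite[Section~1]{KLM}. Klein, Lenoble and M\"uller \cite{KLM} proved
an upper bound with one extra logarithm when the potential has a
bounded density. They count pairs by the Wegner and Minami estimates.

For Bernoulli potentials, all eigenfunctions are still exponentially
localized \cite{CKM}. However, the spectral averaging behind these
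counting estimates is unavailable, and the density of states can be
singular. We determine the order of the conductivity for every
bounded single-site law. Mott's pairs always give the correct order,
provided that they are counted with the integrated density of states
(IDS). The resulting power of $\omega$ need not be two.

\subsection{Model and main results}
Throughout, $(v_j)_{j\in\mathbb Z}$ are iid, and their law $\mu$ has
compact support containing at least two points. On
$\ell^2(\mathbb Z)$, with standard basis $(\ee_j)$, the Hamiltonian
and the velocity are
\[
 (Hu)_j=u_{j-1}+v_ju_j+u_{j+1},\qquad (Ju)_j=\ii(u_{j+1}-u_{j-1}).
\]
The density of states is the probability measure
$\NN(\,\cdot\,)=\EE\langle\ee_0,\1_{(\cdot)}(H)\ee_0\rangle$, and the
IDS is $N(t)=\NN((-\infty,t])$. The measure $\NN$ has no atoms, and
its support is the almost-sure spectrum $\Sigma=\supp\mu+[-2,2]$.

The current correlation measure is the finite positive measure $\mm$
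on $\Sigma^2$ with
\[
 \iint f(s)g(t)\,d\mm(s,t)=\EE\langle\ee_0,Jf(H)Jg(H)\ee_0\rangle.
\]
At inverse temperature $\beta$ and Fermi energy $E$, the occupation
function is $n_{\beta,E}(t)=(1+e^{\beta(t-E)})^{-1}$, with
$n_{\infty,E}=\1_{(-\infty,E]}$. The Kubo conductivity, averaged over
the frequencies in $(0,\omega]$, is
\begin{equation}\label{eq:kubo}
 \sig_{\beta,E}(\omega)=\frac\pi\omega\iint_{0<t-s\leq\omega}
   \frac{n_{\beta,E}(s)-n_{\beta,E}(t)}{t-s}\,d\mm(s,t);
\end{equation}
see \cite[Section~2 and Proposition~3.10]{KLM} and \cite{KM}. One
averages because the conductivity is in general only a measure in the
frequency. We write $X\asymp Y$ if the ratio eventually stays between
two positive constants. We say that \emph{Mott's law holds} if
$\sig_{\beta,E}(\omega)\asymp\omega^2\log^2\omega$ as
$\omega\downarrow0$.

At positive temperature the answer is expressed through
\[
 \CC(\omega)=(\NN\otimes\NN)\{(s,t):|s-t|\leq\omega\}.
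\]

\begin{theorem}[Positive temperature]\label{thm:positive}
For every $0<\beta<\infty$ and $E\in\mathbb R$,
\[
 \sig_{\beta,E}(\omega)\asymp\omega\,\CC(\omega)\log^2\omega
 \qquad(\omega\downarrow0).
\]
If $\NN$ has a density in $L^2(\mathbb R)$, then Mott's law holds.
Otherwise $\sig_{\beta,E}(\omega)/(\omega^2\log^2\omega)\to\infty$.
\end{theorem}

At zero temperature only the behavior of $N$ near $E$ matters.

\begin{theorem}[Zero temperature]\label{thm:zero}\leavevmode
\begin{enumerate}
\item If $|N(t)-N(E)|\asymp|t-E|^\alpha$ as $t\to E$, for some
$\alpha>0$, then
\[
 \sig_{\infty,E}(\omega)\asymp\omega^{2\alpha}\log^2\omega.
\]
In particular, Mott's law holds whenever $0<N'(E)<\infty$.
\item There is $C=C(\mu)$ such that, for $\NN$-almost every $E$ and
all sufficiently small $\omega$,
\[
 |\log\omega|^{-C}\leq
 \frac{\sig_{\infty,E}(\omega)}{[N(E+\omega)-N(E-\omega)]^2}
 \leq|\log\omega|^{C}.
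\]
\end{enumerate}
\end{theorem}

The number $N(E)$ is the filling, that is, the number of particles
per site. Thus the second statement covers Lebesgue-almost every
filling. For atomic laws the two theorems lead to explicit violations
of Mott's law. Let $\gamma(t)$ be the Lyapunov exponent and put
$\gamma_*=\max_\Sigma\gamma$.

\begin{corollary}[Failure of Mott's law]\label{cor:failure}
Suppose that $\mu$ has finite support and entropy
$S=-\sum_v\mu(\{v\})\log\mu(\{v\})$. Then
\[
 \begin{aligned}
 \sig_{\beta,E}(\omega)&\geq\omega^{1+S/\gamma_*+o(1)}
   &&\text{for all }0<\beta<\infty\text{ and }E\in\mathbb R,\\
 \sig_{\infty,E}(\omega)&\geq\omega^{2S/\gamma(E)+o(1)}
   &&\text{for }\NN\text{-almost every }E.
 \end{aligned}
\]
If $v_j$ takes the values $0$ and $\lambda>0$ with equal
probabilities, then $S/\gamma_*\leq\log4/\log(1+\lambda)$. For
$\lambda>3$, Mott's law therefore fails by a power of $\omega$ at
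every positive temperature, and at zero temperature for a set of
fillings of positive measure.
\end{corollary}

In this Bernoulli model the positive-temperature exponent tends to
one as $\lambda\to\infty$, since $\CC\leq1$. Martinelli and Micheli
\cite{MM} showed that $\inf_t\gamma(t)\to\infty$ in the same limit.
For large $\lambda$, the zero-temperature law thus fails at almost
every filling. We do not identify leading constants, and the value
$3$ is only a sufficient threshold.

\subsection{Proof strategy}
Both theorems come from a local estimate, Theorem~\ref{thm:local}.
For an energy window $I$ of length about $\delta$ and IDS mass about
$p$, it says roughly that
\[
 \mm(I\times I)\asymp p^2\delta^2\log^2\delta.
\]
We prove this in a box of length $L\asymp|\log\delta|$. The main
contribution arises when the box has exactly two eigenvalues in $I$.
The matrix element of $J$ between their eigenfunctions is then, up to
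a factor $\ii$, a sum of nonnegative Wronskians $w_j\leq2\delta$, one
for each bond (Lemma~\ref{lem:reduction}).

Run the Pr\"ufer phases at the two ends of $I$ from the left edge of
the box, and let $\tau$ be the first bond where their gap reaches a
fixed size. Define $\widetilde\tau$ in the same way from the right
edge. Two eigenvalues force $\tau\leq\widetilde\tau$. Once these
positions are prescribed, the two events involve disjoint sets of
potentials and are independent.

Their probabilities are computed with the key idea of Han
\cite{Han}. The distribution function $\HH_t$ of the inverse
stationary measure turns the phase at energy $t$ into a process with
the constant drift $1-N(t)$. We start the phases from the forward
stationary law at the center $E$ of $I$. Then
\[
 |\HH_t(\theta_j(E))-\HH_t(\theta_j(t))|
\]
is a nonnegative submartingale whose mean grows by exactly
$|N(t)-N(E)|$ per step (Proposition~\ref{prop:sub}). This gives
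$\PP(\tau=j)\leq Cp$ away from the edge. The drift also gives a
corresponding lower bound (Section~\ref{sec:opening}).

The Wronskians are typically exponentially small in
$\widetilde\tau-\tau$ on the scale $\delta$. Only about $L$ of the
$L^2$ positions of $(\tau,\widetilde\tau)$ therefore matter, and each
has probability at most $Cp^2$. The sum over bonds supplies the
second factor $L$. For the lower bound, we place $\tau$ and
$\widetilde\tau$ close together and show that $w_j$ remains of order
$\delta$ on a fixed fraction of the bonds.

\subsection{Comparison with Klein--Lenoble--M\"uller and Han}
These are the two closest works. The first concerns the same
quantity, and the second provides our main tool.

\medskip
\paragraph{The upper bound for bounded densities.}
In dimension $d$, \cite[Theorem~2.3]{KLM} gives
$\sig_{\infty,E}(\omega)\leq C\omega^2|\log\omega|^{d+2}$ in the
region of complete localization, with $C$ proportional to the squared
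supremum of the single-site density. No lower bound is given. Mott's
exponent is $d+1$, and the difference reflects the question of
whether pairs at shorter distances contribute
\cite[Remark~2.5]{KLM}. Our decay in $\widetilde\tau-\tau$ gives the
exponent $2$ for $d=1$, with no density assumption.
Corollary~\ref{cor:failure} shows that the bound of \cite{KLM} cannot
extend to all Bernoulli laws, with any power of the logarithm. Our
passage to a box by the Helffer--Sj\"ostrand formula follows
\cite{KLM}. We also use the two-by-two determinant of Minami
\cite{Minami}, but we do not average it over a density.

\medskip
\paragraph{The exact drift.}
Han \cite{Han} proves Poisson statistics in IDS coordinates for all
the laws considered here. That theorem describes boxes of length
$1/p$, in which close resonant pairs are negligible. The conductivity
is carried by exactly those pairs. We therefore need their
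probability up to constants, together with information on their
eigenfunctions. Lemma~\ref{lem:drift} is Han's, and the proof of
Lemma~\ref{lem:contraction} follows Han's presentation of Le Page's
estimate \cite{LePage}. The mean value in Proposition~\ref{prop:sub}
is a form of the formula of Duarte, Gorodetski and Kleptsyn
\cite{DGK} for increments of the rotation number.

\subsection{Other related work}
Berezinskii \cite{Berezinskii} obtained the one-dimensional law
diagrammatically at weak disorder. Mott's two-well argument is
developed, at a physical level of rigor, in \cite{KLP,ISOF}. Combes,
Germinet and Hislop \cite{CGH} study $\mm$ near the diagonal in the
localized regime.

For certain small algebraic Bernoulli couplings, Bourgain
\cite{Bourgain14} proved that $N$ is continuously differentiable on
compact subintervals of $(-2,2)$. Theorem~\ref{thm:zero} gives Mott's
law at those energies where this derivative is positive. Splitting a
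box into independent parts to control two close eigenvalues also
goes back to Bourgain \cite{Bourgain13}. Singularity of $\NN$ at
large coupling is due to \cite{CKM,MM}. The comparison of entropy
with $\gamma$ in Lemma~\ref{lem:cover} is a quantitative form of
their idea.

\section{Phase coordinates and the exact drift}\label{sec:phases}

Here we collect the properties of the phase recursion that the proof
needs. Let $\Sigma_0$ be the convex hull of $\Sigma$, and let
$\Sigma_1$ be its closed $1$-neighborhood. Real energies in the
estimates of this section lie in $\Sigma_1$, and constants depend
only on $\mu$.

\subsection{Transfer matrices and contraction}
A solution of $Hu=zu$, viewed as a difference equation, satisfies
$U_j=A_z(v_j)U_{j-1}$, where
\[
 U_j=\begin{pmatrix}u_{j+1}\\u_j\end{pmatrix},\qquad
 A_z(v)=\begin{pmatrix}z-v&-1\\1&0\end{pmatrix}.
\]
Put $M_n(z)=A_z(v_n)\cdots A_z(v_1)$. On complex directions we use
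the chordal metric $d(x,y)=|\det(x,y)|/(\norm x\norm y)$. Real
directions are identified with angles modulo $\pi$ through
$\mathbf u(\theta)=(\cos\theta,\sin\theta)^{\mathsf T}$.

We use the following consequences of Furstenberg's theorem; see
\cite{BL} and \cite[Section~2]{BDF}. The Lyapunov exponent $\gamma$
is positive and continuous on $\mathbb R$. For each real $t$,
$n^{-1}\EE\log\norm{M_n(t)x}\to\gamma(t)$ uniformly over real unit
vectors $x$. The random matrices $A_t(v)$ and $A_t(v)^{-1}$ have
unique stationary probabilities $\nu_t^+$ and $\nu_t^-$ on the real
directions, and these have no atoms. By uniqueness they are weakly
continuous in $t$. Exchanging the two coordinates conjugates
$A_t(v)$ to its inverse, so $\theta\mapsto\pi/2-\theta$ exchanges
$\nu_t^+$ and $\nu_t^-$.

Since resolvents will appear, we need contraction slightly off the
real axis as well.

\begin{lemma}[Contraction near the real axis]\label{lem:contraction}
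There are $r\in(0,1/2)$, $q\in(0,1)$ and $\eta_0>0$ such that, for
$t\in\Sigma_1$, $|z-t|\leq\eta_0$, unit vectors $x,y\in\mathbb C^2$
and $n\geq0$,
\begin{align}
 \EE\norm{M_n(z)x}^{-2r}&\leq Cq^n,\label{eq:growth}\\
 \EE\,d(M_n(z)x,M_n(t)y)^r&\leq Cq^nd(x,y)^r+C|z-t|^r.
 \label{eq:contract}
\end{align}
\end{lemma}

\begin{proof}
Fix $t_0\in\Sigma_1$. The real or the imaginary part of $x$ has norm
at least $2^{-1/2}$. Hence some $n$ satisfies
$\EE\log\norm{M_n(z)x}\geq1$ for every complex unit $x$ and all $z$
near $t_0$. These logarithms are bounded, so expansion in $r$ gives
$\EE\norm{M_n(z)x}^{-2r}\leq1-r$ for all small $r$. Iterating over
independent blocks and covering $\Sigma_1$ by finitely many
neighborhoods proves \eqref{eq:growth}.

For $\det M=1$ we have $d(Mx,My)=d(x,y)/(\norm{Mx}\norm{My})$. Thus
Cauchy--Schwarz gives \eqref{eq:contract} for $z=t$. Choose $n_0$ so
that $Cq^{n_0}\leq1/2$ there. During at most $n_0$ steps, replacing
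$t$ by $z$ moves a direction by at most $C|z-t|$. Since $d^r$ is a
metric, each block of $n_0$ steps halves its mean, up to an error
$C|z-t|^r$. Iteration proves \eqref{eq:contract}, after increasing $q$.
\end{proof}

Let $F_t(v,\cdot):\mathbb R\to\mathbb R$ be the continuous function
for which $\mathbf u(F_t(v,\theta))$ is a positive multiple of
$A_t(v)\mathbf u(\theta)$ and $F_t(v,\pi/2)=\pi$. It commutes with
translation by $\pi$, and differentiation gives
\begin{equation}\label{eq:derivatives}
 \partial_\theta F_t=\frac1{\norm{A_t(v)\mathbf u(\theta)}^2}
     \in[B^{-1},B],\qquad
 \partial_tF_t=-\frac{\cos^2\theta}{\norm{A_t(v)\mathbf u(\theta)}^2}
     \in[-1,0],
\end{equation}
where $B=2+\max\{(t-v)^2:t\in\Sigma_1,\ v\in\supp\mu\}$.

The next lemma keeps random directions away from a prescribed one.
Its first part is Guivarc'h's regularity theorem \cite{Guivarch}. We
include a proof to have uniformity in the energy.

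\begin{lemma}[Separation of directions]\label{lem:separation}
The following hold uniformly in $t\in\Sigma_1$.
\begin{enumerate}
\item An arc of length $\varepsilon$ has $\nu_t^\pm$-mass at most
$C\varepsilon^r$.
\item There are $h_1\in(0,\pi/8]$ and $c>0$ such that, for all real
directions $x,y$, the angle between $M_2(t)x$ and $y$ is at least
$h_1$ with probability at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $\nu_t^-$ and an arc $\mathcal A$ of length
$\varepsilon\leq1/B$. Let $\varepsilon_n$ be the length of
$M_n(t)\mathcal A$. By \eqref{eq:contract},
$\EE\sum_n\sin^r\varepsilon_n\leq C\varepsilon^r$. If $\varepsilon_n$
ever exceeds $1/B$, it first does so in $(1/B,1]$, so this event has
probability at most $C\varepsilon^r$. On the complement,
$\varepsilon_n\to0$ almost surely, and then
$\nu_t^-(M_n(t)\mathcal A)\to0$. Stationarity gives
$\nu_t^-(\mathcal A)=\EE\nu_t^-(M_n(t)\mathcal A)$ for every $n$,
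which proves (1).

For (2), fix two distinct points of $\supp\mu$ and let $v,v'$ range
over them. If $x$ is not vertical, the direction $A_t(v)x$ depends on
$v$. If $x$ is vertical, $A_t(v)x$ is horizontal. So the four
directions $A_t(v')A_t(v)x$ never all coincide. By compactness their
angular diameter is at least some $4h_1>0$, and one of them makes an
angle at least $2h_1$ with $y$. The angle remains at least $h_1$ when
$v$ and $v'$ vary in small fixed neighborhoods, and these have
positive $\mu$-mass.
\end{proof}

\subsection{A box with stationary boundary conditions}
Fix $E\in\Sigma_0$ and an integer $L$, and put
$\Lambda=\{-L+1,\ldots,L\}$. The pair of sites $(j,j+1)$ is called
bond $j$. Choose $\theta^*,\phi^*\in[0,\pi)$ with laws $\nu_E^+$ and
$\nu_E^-$, independently of each other and of the potential. Let
$H_\Lambda$ be the operator on $\ell^2(\Lambda)$ with boundary
conditions
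\[
 U_{-L}\parallel\mathbf u(\theta^*),\qquad
 U_L\parallel\mathbf u(\phi^*).
\]
It is the restriction of $H$ with $\tan\theta^*$ and $\cot\phi^*$
added to the first and last diagonal entries. Both numbers are finite
almost surely.

The left solution $u$ is normalized by $U_{-L}=\mathbf u(\theta^*)$,
and the right solution $\widetilde u$ by
$\widetilde U_L=\mathbf u(\phi^*)$. Their phases are
\[
 \begin{aligned}
 \theta_{-L}(t)&=\theta^*,&\theta_j(t)&=F_t(v_j,\theta_{j-1}(t))
     &&(j>-L),\\
 \phi_L(t)&=\phi^*,&\phi_{j-1}(t)&=F_t(v_j,\cdot)^{-1}(\phi_j(t))
     &&(j\leq L).
 \end{aligned}
\]
The function $\theta_j$ is measurable for
$\FF_j=\sigma(\theta^*,v_i:i\leq j)$, while $\phi_j$ is independent
of $\FF_j$. The process $\pi/2-\phi_{-j}$ has the same law as
$\theta_j$, by the reflection $i\mapsto1-i$ of the sites. Every
statement about left phases therefore has a counterpart for right
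phases, which we use without separate proof.

Induction with \eqref{eq:derivatives} gives
\[
 -\theta_j'(t)=\norm{U_j}^{-2}\sum_{-L<i\leq j}u_i^2,\qquad
 \phi_j'(t)=\norm{\widetilde U_j}^{-2}\sum_{j<i\leq L}\widetilde u_i^2.
\]
For $|j|\leq L$, the function $\Psi_j=\phi_j-\theta_j$ is thus
strictly increasing. The eigenvalues of $H_\Lambda$ are the solutions
of $\Psi_j(t)\in\pi\mathbb Z$. A normalized eigenfunction $\psi$ with
eigenvalue $t$ satisfies
\begin{equation}\label{eq:amplitude}
 \psi(j)^2+\psi(j+1)^2=1/\Psi_j'(t)\qquad(|j|<L).
\end{equation}

For an interval $I=[s,t]$, define the left and right gaps
\[
 D_j(I)=\theta_j(s)-\theta_j(t),\qquad
 \widetilde D_j(I)=\phi_j(t)-\phi_j(s).
\]
They are nonnegative and additive in $I$. With $D_j=D_j(I)$ and
$m\in\mathbb Z$, \eqref{eq:derivatives} yields
\begin{equation}\label{eq:steps}
 \begin{aligned}
 D_j=m\pi+x,\ x\geq0&\ \Longrightarrow\
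       x/B\leq D_{j+1}-m\pi\leq Bx+|I|,\\
 D_j=m\pi-x,\ x\geq0&\ \Longrightarrow\
       x/B-|I|\leq m\pi-D_{j+1}\leq Bx.
 \end{aligned}
\end{equation}
If $|I|\leq\eta_0$, then \eqref{eq:contract} gives
\begin{equation}\label{eq:gapcontract}
 \EE\bigl[|\sin D_{j+n}|^r\mid\FF_j\bigr]
   \leq Cq^n|\sin D_j|^r+C|I|^r,
\end{equation}
and the same holds when $j$ is a stopping time.

\subsection{The drift and a submartingale}
Following \cite{Han}, define $\HH_t(x)=\nu_t^-([0,x])$ for
$0\leq x\leq\pi$, and extend it by $\HH_t(x+\pi)=\HH_t(x)+1$. By
Lemma~\ref{lem:separation} and weak continuity, the map
$t\mapsto\HH_t$ is uniformly continuous on $\Sigma_1$ for the
supremum distance. The following is \cite[Lemma~2.3]{Han}, divided by
$\pi$.

\begin{lemma}[Han's drift identity]\label{lem:drift}
For every $x\in\mathbb R$,
\[
 \int\HH_t(F_t(v,x))\,d\mu(v)=\HH_t(x)+1-N(t).
\]
\end{lemma}

\begin{proof}
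Stationarity says that a forward step preserves the mean
$\nu_t^-$-mass of every arc. So the mean increment of $\HH_t$ has the
same value at any two starting points. Since $\HH_t(x)-x/\pi$ is
bounded, this value is the asymptotic mean number of half-turns of
the phase per step. By Sturm oscillation that number is $1-N(t)$.
\end{proof}

To bound small probabilities we want a nonnegative process with no
error term. We obtain one by using the same function $\HH_t$ for both
phases. The stationary boundary condition keeps its mean exact.

\begin{proposition}[A submartingale with exact mean]\label{prop:sub}
For $t\in\Sigma_1$, the process
$Z_j(t)=|\HH_t(\theta_j(E))-\HH_t(\theta_j(t))|$ is a submartingale,
and
\[
 \EE Z_j(t)=(j+L)\,|N(t)-N(E)|.
\]
\end{proposition}

\begin{proof}
Suppose $t>E$, so that the absolute value can be dropped. The term
$\HH_t(\theta_j(t))$ has conditional drift $1-N(t)$. Since
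$F_E\geq F_t$, the term $\HH_t(\theta_j(E))$ has conditional drift at
least $1-N(t)$. This proves the submartingale property.

The function $\HH_t-\HH_E$ is $\pi$-periodic, and the law of
$\theta_j(E)$ modulo $\pi$ is $\nu_E^+$ for every $j$. Hence
$\HH_t(\theta_j(E))$ has the same mean increment as
$\HH_E(\theta_j(E))$, namely $1-N(E)$. As $Z_{-L}(t)=0$, the formula
follows. For $t<E$, reverse the signs.
\end{proof}

\subsection{Dependence on the energy}
The process $Z_j$ can miss a gap of moderate size, because $\nu_t^-$
may vanish on some arcs. The following deterministic lemma removes
this difficulty by enlarging the window. Write
$I(\varepsilon)=[E-\varepsilon,E+\varepsilon]$.

\begin{lemma}[Gaps over nested windows]\label{lem:shape}
Let $b,b'\in(0,\pi)$, $\varepsilon>0$ and $j\geq-L$.
\begin{enumerate}
\item There is $K'\geq1$, depending only on $b$ and $b'$, such that
$D_j(I(\varepsilon))\geq b'$ implies
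$D_j(I(K'\varepsilon))\geq\pi-b$.
\item If $D_j(I(2\varepsilon))\leq\pi-b$, then
$|\theta_j'|\leq72\pi/(b\varepsilon)$ on $I(\varepsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classical Hermite--Biehler factorization. For real $t$,
the phase $\theta_j(t)$ is an argument of the polynomial
$u_{j+1}(t)+\ii u_j(t)$. Green's identity
\[
 \im\bigl(u_{j+1}(z)\overline{u_j(z)}\bigr)
    =\im z\sum_{-L<i\leq j}|u_i(z)|^2
\]
shows that its zeros $z_k$ lie in the open lower half-plane. Hence
\[
 |\theta_j'(t)|=\sum_k\frac{|\im z_k|}{|t-z_k|^2},
\]
and $D_j(I)$ is the sum of the angles under which the $z_k$ see $I$.
Two facts follow. If some zero lies within $\rho\ell$ of $t$, where
$\rho\leq1$, then
\[
 D_j([t-\ell,t+\ell])\geq\pi-2\arcsin\rho\geq\pi-4\rho.
\]
If no zero lies within $\ell$ of $t$, then $|\theta_j'|$ varies by a
factor of at most $9$ on $[t-\ell/2,t+\ell/2]$.

For (1), put $R=18\pi/b'$ and $K'=4R/b$. If a zero lies within
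$R\varepsilon$ of $E$, apply the first fact. Otherwise the second
gives $D_j(I(R\varepsilon/2))\geq Rb'/18=\pi$.

For (2), let $t\in I(\varepsilon)$. By the first fact, no zero lies
within $b\varepsilon/8$ of $t$. By the second,
$|\theta_j'(t)|\,b\varepsilon/8\leq9D_j(I(2\varepsilon))\leq9\pi$.
\end{proof}

\section{Opening times of the phase gap}\label{sec:opening}

We now use the drift to estimate the probability that the gap opens
at a given bond. The notation fixed here remains in force through
Section~\ref{sec:pairs}.

Put $h=h_1/(8B^3)$. Choose $h_*\in(0,\pi)$ so that all arcs of length
$h_*$ have $\nu_t^-$-mass at most $1/4$. Lemma~\ref{lem:shape} gives
$K\geq2$, depending only on $\mu$, such that
\begin{equation}\label{eq:K}
 D_j(I(2\delta))\geq h/2\quad\Longrightarrow\quad
 D_j(I(K\delta))\geq\pi-h_*.
\end{equation}
Fix an exponent $a\geq1$. Constants may now depend on $\mu$ and $a$,
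and $\delta$ is small in terms of these two data. All estimates are
uniform in $E\in\Sigma_0$. Set
\begin{equation}\label{eq:p}
 p=p(E,\delta)=\NN(I(K\delta))+\delta^a.
\end{equation}
Let $L$ be the least multiple of $8$ with $q^{L/4}\leq\delta^{a+2}$,
so that $L\asymp|\log\delta|$. The opening times are
\[
 \tau=\inf\{j\geq-L:D_j(I(2\delta))\geq h\},\qquad
 \widetilde\tau=\sup\{j\leq L:\widetilde D_j(I(2\delta))\geq h\}.
\]
By \eqref{eq:steps}, the gap at an opening time lies in $[h,\pi/4]$.

Away from the left edge, a pair of left phases is nearly stationary.
Precisely, let $\Phi(x,y)$ be $\pi$-periodic in each variable, with
Lipschitz constant at most $C$. For $s,t\in\Sigma_1$ and
$j,j'\geq-L/2$,
\begin{equation}\label{eq:mixing}
 \bigl|\EE\Phi(\theta_j(s),\theta_j(t))
       -\EE\Phi(\theta_{j'}(s),\theta_{j'}(t))\bigr|
 \leq Cq^{L/2}\leq\delta p.
\end{equation}
Indeed, each pair results from applying $L/2$ iid steps to an
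independent initial pair. Use the same steps for both, and apply
\eqref{eq:contract} at each of the two energies.

\subsection{Upper bounds}
The submartingale controls the probability of an opening somewhere in
the box. Near-stationarity then spreads this bound over the bonds.

\begin{proposition}[Probability of an opening]\label{prop:open}
We have
\begin{align}
 \PP(\tau\leq L)&\leq4Lp,\label{eq:open-total}\\
 \PP(\tau=j)&\leq Cp\qquad(-L/2\leq j\leq L),\label{eq:open-point}\\
 \PP\Bigl(\max_{j\leq L}D_j(I(2\delta))\geq3\pi/2\Bigr)
    &\leq CL^2\delta^rp.\label{eq:open-twice}
\end{align}
\end{proposition}

\begin{proof}
Write $D_j=D_j(I(2\delta))$, and let $\tau'\leq\tau$ be the first $j$
with $D_j\geq h/2$. Put $Z_j=Z_j(E-K\delta)+Z_j(E+K\delta)$. For
small $\delta$, both functions $\HH_{E\pm K\delta}$ are within $1/16$
of $\HH_E$. On $\{\tau'\leq L\}$, \eqref{eq:K} therefore gives
\[
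 Z_{\tau'}\geq\HH_E(\theta_{\tau'}(E-K\delta))
      -\HH_E(\theta_{\tau'}(E+K\delta))-\tfrac14\geq\tfrac12.
\]
By Doob's inequality and Proposition~\ref{prop:sub},
$\PP(\tau'\leq L)\leq2\EE Z_L\leq4Lp$. This proves
\eqref{eq:open-total}.

Take a $\pi$-periodic Lipschitz function $g:\mathbb R\to[0,1]$ that
vanishes within $h/2$ of $\pi\mathbb Z$ and equals one at distance at
least $h$. Then $g(D_j)=0$ before $\tau'$, and $g\leq C|\sin|^r$.
Applying \eqref{eq:gapcontract} at $\tau'$ gives
\[
 \EE\sum_{j\leq L}g(D_j)\leq C(1+L\delta^r)\PP(\tau'\leq L)\leq CLp.
\]
By \eqref{eq:mixing}, the terms with $j\geq-L/2$ have means within
$\delta p$ of one another. Each mean is thus at most $Cp$. Since
$g(D_\tau)=1$, we obtain \eqref{eq:open-point}.

Finally, let $T\geq\tau$ be the first $j$ with $D_j\geq\pi$. By
\eqref{eq:steps}, $D_T\leq\pi+4\delta$, and the gap cannot reach
$3\pi/2$ without visiting $[\pi+h,5\pi/4]$. Given $\FF_T$, such a
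visit within $2L$ steps has probability at most $CL\delta^r$, by
\eqref{eq:gapcontract}. Multiplying by \eqref{eq:open-total} proves
\eqref{eq:open-twice}.
\end{proof}

\subsection{A lower bound}
The drift also forces the gap to pass multiples of $\pi$ at a known
rate. Contraction shows that a nearly complete passage usually
follows soon after an opening.

\begin{proposition}[Nearly complete passages]\label{prop:passage}
Let $I'\subset I(2\delta)$ be a closed interval, $|j|\leq L/4$ and
$k\geq0$. Then
\[
 \PP\bigl(j-k\leq\tau\leq j,\ D_j(I')\geq\pi-2Bh\bigr)
   \geq\NN(I')-Cp\,(q^k+L\delta^r).
\]
\end{proposition}

\begin{proof}
Write $D_i=D_i(I')$. Let $\chi$ equal $0$ on $[0,\pi-h]$ and $1$ on
$[\pi-h/2,\pi]$, and be linear in between. Extend it by
$\chi(x+\pi)=\chi(x)+1$. The conditional mean of
$\chi(D_{i+1})-\chi(D_i)$ is a periodic Lipschitz function of the two
phases at bond $i$, so \eqref{eq:mixing} applies to it. By
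Lemma~\ref{lem:drift}, $\EE\chi(D_n)/n\to\NN(I')$ as $n\to\infty$.
Consequently,
\[
 \EE[\chi(D_{j+1})-\chi(D_j)]\geq\NN(I')-\delta p.
\]
By \eqref{eq:steps}, this increment is at most one. It can be
positive only on the event $\mathcal X$ that $D_j$ lies in
$[\pi-2Bh,\pi-h/2]$ modulo $\pi$. Thus
$\PP(\mathcal X)\geq\NN(I')-\delta p$.

On $\mathcal X$ we have $D_j\geq\pi-2Bh$, and hence $\tau\leq j$.
Moreover, \eqref{eq:gapcontract} gives
\[
 \PP(\mathcal X,\ \tau<j-k)
 \leq C\sum_{i<j-k}\PP(\tau=i)(q^{j-i}+\delta^r)
 \leq Cp\,(q^k+Lq^{L/4}+L\delta^r).
\]
Here we used \eqref{eq:open-point} for the geometric terms with
$i\geq-L/2$, and \eqref{eq:open-total} for the remaining terms.
Subtracting proves the claim.
\end{proof}

\section{Resonant pairs and the current correlation measure}
\label{sec:pairs}

This section combines the estimates from the two edges of the box to
prove the following theorem, with $p=p(E,\delta)$ as in \eqref{eq:p}.

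\begin{theorem}[Local current correlations]\label{thm:local}
For every $a\geq1$ there are $C$ and $\delta_0>0$ such that the
following hold for all $E\in\Sigma_0$ and $0<\delta<\delta_0$.
\begin{enumerate}
\item We have
$\mm\bigl(I(\delta/2)\times I(\delta/2)\bigr)
   \leq Cp^2\delta^2\log^2\delta$.
\item Suppose that $\delta^{1/C}\leq\kappa\leq1/2$, and that
$[E-\delta,E]$ and $[E,E+\delta]$ both have $\NN$-mass at least
$\kappa p$. Then
\[
 \mm\bigl((E-\delta,E)\times(E,E+\delta)\bigr)
    \geq\kappa^Cp^2\delta^2\log^2\delta.
\]
\end{enumerate}
\end{theorem}

\subsection{Reduction to two eigenvalues}
Let $s<t$ be eigenvalues of $H_\Lambda$. Take their normalized
eigenfunctions $\psi_s,\psi_t$ to be positive multiples of the left
solutions, and extend them to the sites $-L$ and $L+1$ by the
boundary conditions. Let $R_j$ be the product of the norms of their
two vectors at bond $j$, and put $\Delta_j=D_j([s,t])$. Their
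Wronskian is
\begin{equation}\label{eq:wronskian}
 w_j=\psi_s(j)\psi_t(j+1)-\psi_s(j+1)\psi_t(j)=R_j\sin\Delta_j.
\end{equation}
We have $w_{\pm L}=0$ and $w_j-w_{j-1}=(t-s)\psi_s(j)\psi_t(j)$.
Hence $|w_j|\leq t-s$, and for $|j|<L$,
\begin{equation}\label{eq:increments}
 \begin{aligned}
 w_{j+1}-w_j&=(t-s)R_j\cos\theta_j(s)\cos\theta_j(t),\\
 w_j-w_{j-1}&=(t-s)R_j\sin\theta_j(s)\sin\theta_j(t).
 \end{aligned}
\end{equation}

Let $\Omega_2$ be the event that $H_\Lambda$ has exactly two
eigenvalues in $I(\delta)$. On this event, $s<t$ denote those
eigenvalues. They are consecutive, so
\begin{equation}\label{eq:consecutive}
 \Delta_j+\widetilde D_j([s,t])=\pi,\qquad 0\leq w_j\leq2\delta
 \qquad(|j|\leq L).
\end{equation}

\begin{lemma}[The two-eigenvalue formula]\label{lem:reduction}
Let $f,g:\mathbb R\to[0,1]$ be smooth and supported in $I(\delta)$,
with $k$th derivatives bounded by $C\delta^{-2k}$ for $k\leq3$. Then
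\[
 \iint f\otimes g\,d\mm
 =\EE\Bigl[\1_{\Omega_2}\bigl(f(s)g(t)+f(t)g(s)\bigr)
          w_0\sum_{|j|<L}w_j\Bigr]+O(\delta^{2+r/2}p^2).
\]
\end{lemma}

\begin{proof}
\emph{1. Passage to the box.}
Let $J_0=\ii(|\ee_0\rangle\langle\ee_1|-|\ee_1\rangle\langle\ee_0|)$.
By translation invariance, the left side equals
$\EE\Tr(J_0f(H)Jg(H))$. This trace involves only the vectors
$f(H)\ee_x$ and $g(H)\ee_x$ with $x\in\{0,1\}$.

Take $\operatorname{Re}z\in I(\delta)$ and $0<\eta=|\im z|\leq\delta$.
Put $G=(H_\Lambda-z)^{-1}$, and extend $G\ee_x$ by zero. Then
$(H-z)G\ee_x-\ee_x$ is supported on the two boundary bonds, so
\[
 \norm{(H-z)^{-1}\ee_x-G\ee_x}\leq C\eta^{-1}\sum_y|G(x,y)|,
\]
where $y$ runs over the first two and last two sites of $\Lambda$. If
$y\geq L-1$, the function $G(\cdot,y)$ is a multiple of the left
solution on the sites up to $y$, and its norm is at most $\eta^{-1}$.
Therefore
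\[
 |G(x,y)|\leq\eta^{-1}\min\{1,\norm{U_0}/\norm{U_{L-2}}\}.
\]
By \eqref{eq:growth}, the mean of the right side is at most
$C\eta^{-1}q^L$. Reflection handles the other two sites. So the mean
norm of the resolvent difference is at most $C\eta^{-2}q^L$.

Use the Helffer--Sj\"ostrand formula \cite[Section~2.2]{Davies} with
the second-order extension $\widetilde f$, cut off at
$|\im z|=\delta$. It satisfies
$|\bar\partial\widetilde f|\leq C\eta^2\delta^{-6}$ on a support of
area at most $4\delta^2$. Thus
\[
 \EE\norm{f(H)\ee_x-f(H_\Lambda)\ee_x}
    \leq C\delta^{-4}q^L\leq C\delta^4p^2,
\]
and the same holds for $g$. Up to this error we may replace $H$ by
$H_\Lambda$. Expanding in eigenfunctions, with the diagonal terms
vanishing, gives
\begin{equation}\label{eq:expansion}
 \Tr\bigl(J_0f(H_\Lambda)Jg(H_\Lambda)\bigr)
  =\sum_{s<t}\bigl(f(s)g(t)+f(t)g(s)\bigr)w_0\sum_{|j|<L}w_j.
\end{equation}

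\smallskip\noindent
\emph{2. Three or more eigenvalues.}
If $I(\delta)$ contains three eigenvalues, then
$D_j(I(2\delta))+\widetilde D_j(I(2\delta))\geq2\pi$ at every bond of
the box. Taking $j=L$ shows that $\tau\leq L$. Taking $j=\tau$ then
gives $\widetilde D_\tau(I(2\delta))\geq3\pi/2$. The event
$\{\tau=j\}$ is independent of $\widetilde D_j$. By
\eqref{eq:open-total} and the reflection of \eqref{eq:open-twice},
three eigenvalues occur with probability at most $CL^3\delta^rp^2$.
The sum \eqref{eq:expansion} is always bounded in modulus by
$CL^3\delta^2$. So this event contributes $O(L^6\delta^{2+r}p^2)$.
\end{proof}

\subsection{The upper bound}
Two bounds on the Wronskian are needed. The first locates its
maximum, up to a factor, between the opening times.

\begin{lemma}[Location of the largest Wronskian]\label{lem:location}
On $\Omega_2$ there is a bond $j$ with $|j|<L$ and
$\tau\leq j\leq\widetilde\tau$ such that $\max_kw_k\leq2w_j$.
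\end{lemma}

\begin{proof}
For angles with difference $\Delta$, the product of the cosines is at
least $-\sin^2(\Delta/2)$, and the product of the sines is at most
$\cos^2(\Delta/2)$. With \eqref{eq:wronskian} and
\eqref{eq:increments}, this gives
\[
 w_{k+1}\geq(1-\delta)w_k\ \text{ if }\Delta_k\leq\pi/2,\qquad
 w_{k-1}\geq(1-\delta)w_k\ \text{ if }\Delta_k\geq\pi/2.
\]
Start at a bond where $w_k$ is maximal. If $\Delta_k<h$, move right
until $\Delta\geq h$. If $\Delta_k>\pi-h$, move left until
$\Delta\leq\pi-h$. The walk stops because $\Delta_{-L}=0$ and
$\Delta_L=\pi$. By \eqref{eq:steps}, its reflection and
\eqref{eq:consecutive}, it stops at a bond $j$ with
$h\leq\Delta_j\leq\pi-h$. Both gaps over $[s,t]$ are then at least
$h$, so $\tau\leq j\leq\widetilde\tau$. Finally,
$w_j\geq(1-\delta)^{2L}w_k\geq w_k/2$.
\end{proof}

The second bound shows that the Wronskian is small when the opening
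times are far apart.

\begin{lemma}[Decay between the opening times]\label{lem:decay}
For $-L<i\leq j\leq i'<L$,
\[
 \EE\bigl[w_j^2\,\1_{\Omega_2\cap\{\tau=i,\,\widetilde\tau=i'\}}\bigr]
 \leq C\delta^2\bigl(q^{(i'-i)/8}+\delta^{r/4}\bigr)\,
       \PP(\tau=i)\,\PP(\widetilde\tau=i').
\]
\end{lemma}

\begin{proof}
\emph{1. Minami's determinant.}
Take the left and right solutions at $z=E+\ii\delta$, and let $x$ and
$y$ be the directions of $U_j$ and $\widetilde U_j$. The block of
$(H_\Lambda-z)^{-1}$ on the sites $j,j+1$ is $Q^{-1}$, where
\[
 Q=\begin{pmatrix}-u_{j+1}/u_j&1\\
        1&-\widetilde u_j/\widetilde u_{j+1}\end{pmatrix}.
\]
Since $\im Q^{-1}=-Q^{-1}(\im Q)\overline Q{}^{-1}$,
\[
 \det\im Q^{-1}=\frac{\det\im Q}{|\det Q|^2}
   =\frac{d(x,\bar x)\,d(y,\bar y)}{4\,d(x,y)^2}.
\]
In the spectral expansion of $\im Q^{-1}$, every term is positive
semidefinite, and the eigenvalues $s,t$ have weights at least
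$1/(2\delta)$. Hence $\det\im Q^{-1}\geq w_j^2/(4\delta^2)$ on
$\Omega_2$. Together with \eqref{eq:consecutive}, this yields
\[
 w_j^2\1_{\Omega_2}\leq4\delta^2\,\Xi,\qquad
 \Xi=\min\Bigl\{1,\frac{d(x,\bar x)\,d(y,\bar y)}{d(x,y)^2}\Bigr\}.
\]

\smallskip\noindent
\emph{2. Averaging over the intermediate sites.}
By reflection, assume that $k=j-i\geq(i'-i)/2$. Condition on all
variables except $v_{i+1},\ldots,v_j$. This fixes $U_i$, $y$ and both
events $\{\tau=i\}$ and $\{\widetilde\tau=i'\}$. We claim that the
conditional mean of $\Xi$ is at most $C\varepsilon^{r/4}$, where
$\varepsilon^r=q^k+\delta^r$. We may suppose $\varepsilon\leq1$.

Place an independent direction of law $\nu_E^+$ at bond $i$ and
propagate it to bond $j$ at the real energy $E$. The result $X$ is a
real direction with law $\nu_E^+$. By \eqref{eq:contract} and
Lemma~\ref{lem:separation}, the inequalities
\[
 d(x,X)\leq\varepsilon^{3/4},\qquad d(X,y)\geq2\varepsilon^{1/4}
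\]
hold outside an event of conditional probability at most
$C\varepsilon^{r/4}$. They imply $d(x,\bar x)\leq2\varepsilon^{3/4}$
and $d(x,y)\geq\varepsilon^{1/4}$, so that
$\Xi\leq2\varepsilon^{1/4}$. This proves the claim. The two events
are independent because $i\leq i'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(1)]
The last two lemmas give
\[
 \EE\bigl[\1_{\Omega_2}\max_kw_k^2\bigr]
 \leq C\delta^2\!\!\sum_{-L<i\leq i'<L}\!\!(i'-i+1)
    \bigl(q^{(i'-i)/8}+\delta^{r/4}\bigr)
    \PP(\tau=i)\PP(\widetilde\tau=i').
\]
By \eqref{eq:open-total}, the terms containing $\delta^{r/4}$ sum to
at most $CL^3\delta^{r/4}p^2$. For the geometric terms with
$i\geq-L/2$, use \eqref{eq:open-point} and sum first over $i$, then
over $i'$. They give at most $CLp^2$. By reflection, so do the
geometric terms with $i'\leq L/2$. The remaining ones have $i'-i>L$
and give at most $CL^3q^{L/8}p^2$. Altogether,
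\[
 \EE\bigl[\1_{\Omega_2}\max_kw_k^2\bigr]\leq CL\delta^2p^2.
\]
Apply Lemma~\ref{lem:reduction} with $f=g$ equal to one on
$I(\delta/2)$, and use $w_0\sum_jw_j\leq2L\max_kw_k^2$.
\end{proof}

\subsection{The lower bound}
We now build a resonant pair from a passage on the left below $E$ and
a passage on the right above $E$. Two free sites between them keep
the phases at energy $E$ apart.

\begin{proof}[Proof of Theorem~\ref{thm:local}(2)]
Put $I_1=[E-\delta,E]$ and $I_2=[E,E+\delta]$. Let $k$ be the least
nonnegative integer for which $Cq^k\leq\kappa/4$ in
Proposition~\ref{prop:passage}, and set $b=B^{-k-3}$. Since
$\kappa\leq1/2$, we have $k+1\leq C_1|\log\kappa|$ and
$b\geq\kappa^{C_1}$ for a constant $C_1$. By taking the constant in
the theorem large, we may assume that $\kappa$ and $b$ both exceed
$\delta^{r/20}$. Let $\ell=\lfloor c|\log\delta|\rfloor$, with $c>0$
so small that $B^\ell\leq\delta^{-1/4}$ and $\ell\leq L/8$.

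\smallskip\noindent
\emph{1. The events.}
For $|m|\leq\ell$, let $\mathcal E_m$ be the event that
\[
 \begin{gathered}
 m-2-k\leq\tau\leq m-2,\qquad D_{m-2}(I_1)\geq\pi-2Bh,\\
 m\leq\widetilde\tau\leq m+k,\qquad\widetilde D_m(I_2)\geq\pi-2Bh,\\
 \dist(\Psi_m(E),\pi\mathbb Z)\geq h_1.
 \end{gathered}
\]
The first two lines are independent, and each has probability at
least $\kappa p/2$ by Proposition~\ref{prop:passage}. Neither
involves $v_{m-1}$ or $v_m$. Applying Lemma~\ref{lem:separation}(2)
to these two variables gives $\PP(\mathcal E_m)\geq c\kappa^2p^2$.
The condition on $\tau$ allows at most $k+1$ of the events to occur
together. Hence
\begin{equation}\label{eq:union}
 \PP\Bigl(\bigcup_{|m|\leq\ell}\mathcal E_m\Bigr)
     \geq\frac{c\,\ell\kappa^2p^2}{k+1}.
\end{equation}

\smallskip\noindent
\emph{2. The two eigenvalues.}
Assume $\mathcal E_m$. The left gap over $I(2\delta)$ is below $h$ at
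bond $\tau-1$, which is at most $k+3$ steps before $m$. By
\eqref{eq:steps}, it is at most $\pi-b$ up to bond $m$. Likewise
$\widetilde D_m(I(2\delta))\leq\pi-b$. Lemma~\ref{lem:shape}(2) gives
\begin{equation}\label{eq:slope}
 \Psi_m'\leq C/(b\delta)\quad\text{on }I(\delta).
\end{equation}
Since $2B^3h=h_1/4$, \eqref{eq:steps} and additivity also give
\[
 D_m(I_1),\ \widetilde D_m(I_2)\geq\pi-h_1/4,\qquad
 D_m(I_2),\ \widetilde D_m(I_1)\leq h_1/4.
\]
Subtract a multiple of $\pi$ from $\Psi_m$ so that
$\Psi_m(E)\in[h_1,\pi-h_1]$. Then
\[
 \Psi_m(E-\delta)\leq-h_1/2,\qquad\Psi_m(E+\delta)\geq\pi+h_1/2.
\]
So there are eigenvalues $s\in I_1$ and $t\in I_2$ with $\Psi_m(s)=0$
and $\Psi_m(t)=\pi$. The total increase of $\Psi_m$ on $I(\delta)$ is
less than $2\pi$, so $\Omega_2$ occurs. By \eqref{eq:slope}, both
eigenvalues are at distance at least $cb\delta\geq\delta^2$ from $E$
and $E\pm\delta$.

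\smallskip\noindent
\emph{3. The Wronskian.}
We have
\[
 \Delta_m=\Psi_m(E)-\widetilde D_m([s,E])+D_m([E,t])
     \in[h_1/2,\pi-h_1/2].
\]
Equations \eqref{eq:amplitude} and \eqref{eq:slope} give
$R_m\geq cb\delta$, and hence $w_m\geq cb\delta$.

By \eqref{eq:steps}, its reflection and \eqref{eq:consecutive}, one
step in either direction takes the distance $x$ of $\Delta_j$ from
$\{0,\pi\}$ to at least $x/B-2\delta$. Our choice of $\ell$ therefore
gives $\sin\Delta_j\geq\delta^{1/2}$ for $|j-m|\leq\ell$. On these
bonds \eqref{eq:increments} gives
$|w_{j\pm1}-w_j|\leq2\delta^{1/2}w_j$, so $w_j\geq w_m/2$. Bond $0$
is among them, and all the other Wronskians are nonnegative. Thus
\begin{equation}\label{eq:dipole}
 w_0\sum_{|j|<L}w_j\geq c\,\ell\,b^2\delta^2
 \quad\text{on }\mathcal E_m.
\end{equation}

\smallskip\noindent
\emph{4. Conclusion.}
Choose $f$ and $g$ as in Lemma~\ref{lem:reduction}, supported in the
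interiors of $I_1$ and $I_2$, and equal to one there except within
$\delta^2$ of the endpoints. The integrand in that lemma is
nonnegative. By \eqref{eq:union} and \eqref{eq:dipole},
\[
 \iint f\otimes g\,d\mm\geq
 \Bigl(\frac{c\,\ell^2b^2\kappa^2}{k+1}-C\delta^{r/2}\Bigr)\delta^2p^2.
\]
Since $b^2\kappa^2\geq\delta^{r/5}$ and $k+1\leq C|\log\delta|$, the
error is less than half of the main term. The bounds on $k$ and $b$
in terms of $\kappa$ finish the proof.
\end{proof}

\section{The conductivity and the Bernoulli model}\label{sec:conductivity}

It remains to sum the local estimate over energy windows, and to
bound the concentration of $\NN$ from below for atomic laws.

\subsection{Positive temperature}
At positive temperature all windows contribute. The hypothesis of the
local lower bound may fail for some of them, but those carry only a
small part of $\CC(\omega)$.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
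On $\Sigma^2$, the difference quotient in \eqref{eq:kubo} lies
between two positive constants. For
$\mathcal S=\{(s,t):0<t-s\leq\omega\}$, we must therefore show that
$\mm(\mathcal S)\asymp\CC(\omega)\,\omega^2\log^2\omega$.

Divide $\mathbb R$ into consecutive cells of length $\omega/2$, and
keep the $O(1/\omega)$ cells that meet $\Sigma_0$. Let $x_k$ be their
$\NN$-masses. By Cauchy--Schwarz,
\begin{equation}\label{eq:cells}
 \CC(\omega)\asymp\sum_kx_k^2\geq c\omega.
\end{equation}
In the $k$th cell choose $E_k\in\Sigma_0$ that divides its mass into
two equal parts. This is possible because $N$ is continuous. Take
$a=1$ and put $p_k=p(E_k,\delta)$. For $\delta\leq4\omega$, the
number $p_k$ is at most $4\omega$ plus the mass of boundedly many
neighboring cells. Hence
\begin{equation}\label{eq:sum-p}
 \sum_kp_k^2\leq C\sum_kx_k^2.
\end{equation}

For the upper bound take $\delta=4\omega$. The squares
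$[E_k-2\omega,E_k+2\omega]^2$ cover $\mathcal S\cap\Sigma^2$, so
Theorem~\ref{thm:local}(1) and \eqref{eq:sum-p} suffice.

For the lower bound take $\delta=\omega/2$. By \eqref{eq:sum-p}, a
small constant $\kappa$ ensures that the cells with $x_k<2\kappa p_k$
carry at most half of $\sum_kx_k^2$. Theorem~\ref{thm:local}(2)
applies to every other cell, and there $p_k\geq x_k$. The rectangles
$(E_k-\delta,E_k)\times(E_k,E_k+\delta)$ lie in $\mathcal S$ and have
bounded overlap. Summing over them proves the lower bound.

If $\NN$ has a density $\varrho\in L^2$, then
$\CC(\omega)\leq2\omega\norm\varrho_2^2$. With \eqref{eq:cells}, this
gives Mott's law. Conversely,
\[
 \norm{\NN*\omega^{-1}\1_{[0,\omega]}}_2^2\leq\CC(\omega)/\omega.
\]
If the right side is bounded along some sequence
$\omega\downarrow0$, weak compactness gives $\NN$ a density in $L^2$.
In all other cases $\CC(\omega)/\omega\to\infty$.
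\end{proof}

\subsection{Zero temperature}
Now \eqref{eq:kubo} involves only pairs with $s\leq E<t$.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
In both parts $E\in\Sigma$. The pairs with
$2^{-k-1}\omega<t-s\leq2^{-k}\omega$ lie in $I(2^{-k}\omega)^2$.
Since $p(E,\cdot)$ is increasing, Theorem~\ref{thm:local}(1) gives
\begin{equation}\label{eq:zero-upper}
 \sig_{\infty,E}(\omega)
 \leq C\sum_{k\geq0}2^{-k}p(E,2\omega)^2\log^2(2^{1-k}\omega)
 \leq Cp(E,2\omega)^2\log^2\omega.
\end{equation}
If the hypothesis of Theorem~\ref{thm:local}(2) holds for
$\delta=\omega/2$, then
\begin{equation}\label{eq:zero-lower}
 \sig_{\infty,E}(\omega)\geq c\,\kappa^Cp(E,\omega/2)^2\log^2\omega.
\end{equation}
For (1), take $a=\max\{1,\alpha\}$. Then
$p(E,\delta)\asymp\delta^\alpha$, and a constant $\kappa$ is allowed.

For (2), take $a=1$. For a dyadic interval $Q$ of length $2^{-n}$
that meets $\Sigma$, let $y_Q$ be $2^{3-n}$ plus the $\NN$-mass of
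the $2^{3-n}K$-neighborhood of $Q$. Then $\sum_Qy_Q\leq C$. Each
$E\in Q$ divides $Q$ into two parts. The points for which one part
has mass less than $n^{-2}y_Q$ form a set of mass at most
$2n^{-2}y_Q$. By Borel--Cantelli, $\NN$-almost every $E$ avoids these
sets for all large $n$.

For such $E$ and $2^{1-n}\leq\omega<2^{2-n}$, both halves of
$I(\omega/2)$ have mass at least $n^{-2}y_Q\geq n^{-2}p(E,2\omega)$.
We may thus use $\kappa=n^{-2}$ in \eqref{eq:zero-lower}. Moreover,
\[
 \NN(I(\omega))\leq p(E,\omega/2)\leq p(E,2\omega)
     \leq n^2\NN(I(\omega)).
\]
Since $n\asymp|\log\omega|$, the claim follows from
\eqref{eq:zero-upper} and \eqref{eq:zero-lower}.
\end{proof}

\subsection{Entropy and the failure of Mott's law}
We use localization at the Lyapunov rate
\cite[Theorems~1.1 and~1.2]{BDF}. Almost surely, $H$ has an
orthonormal basis of eigenfunctions, and an eigenfunction $\psi$ with
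eigenvalue $t$ satisfies
$\limsup_{|j|\to\infty}|j|^{-1}\log|\psi(j)|\leq-\gamma(t)$. Such an
eigenvalue is nearly determined by a finite word of the potential,
and there are few typical words.

\begin{lemma}[Covering the eigenvalues]\label{lem:cover}
Let $\mu$ have finite support and entropy $S$. For $g>0$ and $S'>S$,
the restriction of $\NN$ to $\{\gamma>g\}$ is carried by countably
many compact sets of upper box dimension at most $S'/g$.
\end{lemma}

\begin{proof}
Let $\mathcal W_\ell$ be the set of words on $[-\ell,\ell]$ that have
probability at least $e^{-2\ell S'}$. It has at most $e^{2\ell S'}$
elements. Almost surely it contains the word of the potential for all
large $\ell$. Let $X_n$ be the set of energies $t$ for which some
potential with values in $\supp\mu$ has a normalized real
eigenfunction $\psi$ with eigenvalue $t$ such that
\[
 (v_j)_{|j|\leq\ell}\in\mathcal W_\ell,\qquad
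 |\psi(\pm\ell)|\leq e^{-g\ell}\qquad\text{for all }\ell\geq n.
\]
Since $\NN$ is the mean spectral measure of $\ee_0$, the closures of
the $X_n$ carry its restriction to $\{\gamma>g\}$.

Fix $n$ and a large $\ell$. If $t,t'\in X_n$ arise from potentials
with the same word on $[-\ell,\ell]$, Green's identity gives
\[
 |t-t'|\,\Bigl|\sum_{|j|\leq\ell}\psi(j)\psi'(j)\Bigr|\leq4e^{-2g\ell}.
\]
Suppose that $2\ell+2$ such energies had mutual distances greater
than $100\ell e^{-2g\ell}$. The Gram matrix of the restricted
eigenfunctions would have diagonal entries at least $1/2$ and other
entries of modulus less than $1/(25\ell)$. It would be invertible,
which is impossible in dimension $2\ell+1$. Hence $X_n$ is covered by
$(2\ell+1)e^{2\ell S'}$ closed intervals of length
$200\ell e^{-2g\ell}$, for every large $\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:failure}]
Let $g<\gamma_*$ and $S'>S$. Since $\gamma$ is continuous and
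$\supp\NN=\Sigma$, the set $\{\gamma>g\}$ has positive mass. So does
one of the compact sets in Lemma~\ref{lem:cover}. This set meets at
most $\omega^{-S'/g-o(1)}$ cells of length $\omega$, and
Cauchy--Schwarz gives $\CC(\omega)\geq\omega^{S'/g+o(1)}$. Let
$g\uparrow\gamma_*$ and $S'\downarrow S$. The first bound now follows
from Theorem~\ref{thm:positive}.

Next let $X$ be compact with upper box dimension less than $\alpha$.
The dyadic intervals of length $2^{-n}$ that meet $X$ and have mass
less than $2^{-n\alpha}$ have total mass exponentially small in $n$.
By Borel--Cantelli, $\NN(I(\omega))\geq(\omega/2)^\alpha$ for
$\NN$-almost every $E\in X$ and all small $\omega$. Applying
Lemma~\ref{lem:cover} with rational parameters gives
\[
 \NN(I(\omega))\geq\omega^{S/\gamma(E)+o(1)}
 \quad\text{for }\NN\text{-almost every }E.
\]
Theorem~\ref{thm:zero}(2) gives the second bound.

Finally, consider the symmetric law on $\{0,\lambda\}$, for which
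$S=\log2$. At the energy $\lambda+2\in\Sigma$, take the solution with
$u_0=u_1=1$. By induction, its ratios $x_j=u_{j+1}/u_j$ satisfy
\[
 x_j=\lambda+2-v_j-1/x_{j-1}\geq1+\lambda-v_j\geq1.
\]
The law of large numbers gives
$\gamma_*\geq\gamma(\lambda+2)\geq\frac12\log(1+\lambda)$. For
$\lambda>3$ this exceeds $S$, and then $\{\gamma>S\}$ has positive
$\NN$-mass.
\end{proof}

\appendix
\section{External inputs and AI disclosure}
This paper was written by an AI system, and its proofs have not been
formalized. Beyond standard spectral theory,
Theorems~\ref{thm:positive} and~\ref{thm:zero} rely on the
consequences of Furstenberg's theorem stated in
Section~\ref{sec:phases}. The results taken from \cite{Han} are
proved again where they appear. Corollary~\ref{cor:failure} also uses
the localization theorem quoted in Section~\ref{sec:conductivity}.

\end{document}
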